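\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{rema}[prop]{Remark}

\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\df}{def}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}

\title[Upper bounds for Campana curves]{Campana orbifolds satisfy the Batyrev--Manin upper bound in large characteristic}
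\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a Fano orbifold, away from one proper closed subset, the dimension of a family of Campana curves is at most its anticanonical degree plus a constant. This holds in characteristic $0$ and in large characteristic, uniformly in the degree and the genus. As an application, we bound the number of Campana points on any smooth Campana orbifold over a global function field of large characteristic, with an exponent arbitrarily close to the one predicted by Manin's conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Curves are smooth, projective and geometrically connected, and varieties are integral. The following objects come from Campana's classification theory \cite{Cam04}.

\begin{defi}
A {\it smooth Campana orbifold} $(X,\Delta)$ consists of a smooth projective geometrically integral variety $X$ and a divisor
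\[
\Delta=\sum_i\left(1-\frac1{m_i}\right)D_i,\qquad m_i\in\ZZ_{\geq1}\cup\{\infty\},
\]
where the $D_i$ are smooth divisors crossing transversally. We put $D=\sum_iD_i$. The orbifold is {\it Fano} if every $m_i$ is finite and $-(K_X+\Delta)$ is ample.
\end{defi}

Suppose that the ground field is a global field $K$. Fix a projective model and a finite set of places $\Sigma$ containing the archimedean ones. A point of $(X\setminus D)(K)$ has a contact order $c_{v,i}$ with $D_i$ at each $v\notin\Sigma$. It is a {\it Campana point} if each $c_{v,i}$ is $0$ or at least $m_i$. It is a {\it weak Campana point} if $c_{v,i}=0$ whenever $m_i=\infty$, and each sum $\sum_i c_{v,i}/m_i$ is $0$ or at least $1$. For an open set $U\subset X$ and an ample $\QQ$-divisor $L$, let $N(U,L,T)$ count the weak Campana points of $U$ of $L$-height at most $T$. These include the Campana points. Put
\[
a(X,\Delta,L)=\min\{t\geq0\mid K_X+\Delta+tL\text{ is pseudo-effective}\}.
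\]

Lehmann and Tanimoto \cite{LT26} showed that Fano orbifolds in characteristic $0$ carry free Campana curves, and Chen and Tseng \cite{CT26} showed that these can be taken to be rational; see also \cite{Xu26}. With existence settled, the next problem is to count them. The following is the orbifold form of the upper bound conjectured by Batyrev and Manin \cite{BM90}, with the exponent predicted in \cite{PSTVA}.

\begin{conj}\label{conj:upper}
Let $(X,\Delta)$ be a smooth Campana orbifold over a number field and let $L$ be ample. For every $\epsilon>0$ there is a dense open $U\subset X$ with $N(U,L,T)=O(T^{a(X,\Delta,L)+\epsilon})$.
\end{conj}

Counts of the predicted size have been obtained in the presence of a group action or of many variables, e.g., \cite{PSTVA,PS24,BY21}, and \cite{CLT26} over function fields. Over $\QQ$, sums of three squareful numbers are already a difficult case \cite{BVV12}.

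We prove a function field analogue of Conjecture~\ref{conj:upper} for all smooth Campana orbifolds. Say that $(X,\Delta)$ has {\it complexity at most $e$} if $X\subset\PP^e$, there are at most $e$ divisors $D_i$, and $X$ and the $D_i$ are cut out as schemes by forms of degree at most $e$. Over a function field this puts no restriction on the heights of the coefficients, and $X$ need not be isotrivial.

\begin{theo}\label{theo:main}
Fix $e$ and $\epsilon>0$. There is a number $p_0$ with the following property. Let $(X,\Delta)$ be a smooth Campana orbifold of complexity at most $e$ over a global function field of characteristic $p>p_0$. Then there is a dense open $U\subset X$ with
\[
N(U,\cO(1),T)=O\big(T^{a(X,\Delta,\cO(1))+\epsilon}\big).
\]
\end{theo}

For Fano orbifolds, neither $p_0$ nor $U$ has to depend on $\epsilon$.

\begin{theo}\label{theo:fano}
Fix $e$. There are numbers $p_0$ and $C$ with the following property. Let $(X,\Delta)$ be a Fano orbifold of complexity at most $e$, with all $m_i\leq e$, over a global function field of characteristic $p>p_0$ with constant field $\FF_q$. Then there is a dense open $U\subset X$ with
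\[
N(U,-(K_X+\Delta),T)=O\big(T^{1+C/\log q}\big).
\]
\end{theo}

For example, let $G$ be a nonsingular form of degree $\delta$ in $n+1$ variables over $\FF_q[t]$, and suppose $a=n+1-\delta(1-\frac1m)>0$. If $p$ is large in terms of $n,\delta,m$, then outside a proper closed subset there are $O(q^{ad(1+C/\log q)})$ primitive vectors of degree at most $d$ at which $G$ takes an $m$-full value.

\begin{rema}
Some condition on $p$ is necessary. If $D\subset\PP^n$ is defined over $\FF_q$ and all $m_i\leq p$, then every point outside $D$ whose coordinates are $p$-th powers is a Campana point. So $N(U,\cO(1),T)\gg T^{(n+1)/p}$ for every $U$. In particular, $p_0$ must depend on $\epsilon$ in Theorem~\ref{theo:main}. Our $p_0$ is not effective. We prove upper bounds only, and we do not address asymptotic formulas or Zariski density.
\end{rema}

Both theorems come from a bound on the dimension of families of curves (Theorem~\ref{theo:dimension}). We state it here in the setting of \cite{LT26}. There $X$ is normal and projective, $(X,\Delta)$ is klt, and {\it weak Fano} means that $-(K_X+\Delta)$ is big and nef. A {\it Campana curve} is a map $P$ from a curve to the simple normal crossings locus of $(X,D)$, with image not contained in $D$, whose nonzero contact orders with $D_i$ are at least $m_i$. It is {\it divisible} if they are multiples of $m_i$. We write $L\cdot P$ for $\deg P^*L$.

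\begin{theo}\label{theo:geometric}
Let $(X,\Delta)$ be a klt weak Fano orbifold of dimension $n$ over an algebraically closed field of characteristic $0$. There are a proper closed subset $V\subset X$ and a constant $c$ such that, for any curve $B$ and any irreducible family $W\subset\Mor(B,X)$ of Campana curves $P$ not contained in $V$,
\[
\dim W\leq-(K_X+\Delta)\cdot P+c.
\]
For $B=\PP^1$ one can take $c=n$. If these data are spread out over a finitely generated domain $A$, the same bounds hold on every geometric fiber over a dense open subset of $\Spec A$.
\end{theo}

The bound is sharp. A divisible curve lifts to the root stack, so it moves in a family of dimension at least $-(K_X+\Delta)\cdot P+n(1-g(B))$. By \cite[Theorem 4.1]{LT26} there are dominant families of this kind of arbitrarily large degree, with $B$ fixed. We also see that every component of the space of divisible Campana rational curves not contained in $V$ has the expected dimension. For smooth varieties with $\Delta=0$ in characteristic $0$, the statement on rational curves is due to \cite{LT19}, building on \cite{HJ17}, and higher genus curves are studied in \cite{LRT23}. Del Pezzo surfaces in characteristic $p$ are treated in \cite{BLRT23}.

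In characteristic $0$, a family of curves can be studied on the subvariety it sweeps out. This fails in characteristic $p$, where the evaluation map may be inseparable. Spreading out does not help either, because the degree is unbounded for each $p$. We replace the swept out locus by an auxiliary subvariety along which the curves move separably. We choose it so that the remaining number of moduli is negligible compared to its height (Theorem~\ref{theo:auxiliary}). We then show that a positive multiple of this height can be subtracted from the dimension bound (Proposition~\ref{prop:positivity}).

The auxiliary subvariety is produced by a Wronskian version of the algebraicity criterion of Bost \cite{Bost01} and Bogomolov--McQuillan \cite{BMcQ16}. The idea of playing such a criterion against the positivity of a relative canonical class is taken from Campana--P\u{a}un \cite{CP19}, and the use of fiber powers from Viehweg \cite{Vie83}.

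\section{Background}

A $\QQ$-divisor is {\it $\QQ$-effective} if it is $\QQ$-linearly equivalent to an effective one. We abbreviate simple normal crossings to SNC.

\subsection{Derivations and families of curves}\label{ss:derivations}

Let $B$ be a curve over an algebraically closed field $k$, and let $\Lambda/k$ be a finitely generated field extension. Put
\[
\Omega=\Lambda(B),\qquad \fd=\Der_k(\Lambda).
\]
Then $\dim_\Lambda\fd=\trdeg_k\Lambda$. We let $\fd$ act on $\Omega$, trivially on $k(B)$. This action preserves every local ring of $B_\Lambda$.

For $z\in\Omega^s$, let $h(z)$ be the degree of $(1:z)^*\cO(1)$ on $B_\Lambda$. Let $\fd_z\subset\fd$ be the annihilator of $z$, and let $\rho(z)$ be its codimension over $\Lambda$. The {\it rank} of a subset $\fg\subset\fd$ {\it on $z$} is the dimension of the $\Omega$-span of the vectors $\partial z$ for $\partial\in\fg$. Using affine coordinates, we define $\fd_P$, $\rho(P)$ and the rank on $P$ for an $\Omega$-point $P$ of a $k$-variety.

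Let $(Y,D_Y)$ be a smooth projective SNC pair over $k$, and let $P:B_\Lambda\to Y$ have image not contained in $D_Y$. Each $\partial\in\fd$ gives a section $\partial P$ of $P^*T_Y$. Let $\varpi$ be a uniformizer at a closed point $b$. Let $y_j$ be local equations for the components of $D_Y$ through $P(b)$, and put $c_j=\ord_bP^*y_j$. Logarithmic differentiation gives, near $b$,
\begin{equation}\label{eq:local}
\partial P\equiv\frac{\partial\varpi}{\varpi}\sum_jc_j\,y_j\frac{\partial}{\partial y_j}\pmod{P^*T_Y(-\log D_Y)}.
\end{equation}
The same formula holds when $\partial$ is a local vector field on $B$. We define
\[
\cN_P=P^*T_Y(-\log D_Y)+dP(T_B)\ \subset\ P^*T_Y .
\]
A point $b\in P^{-1}(D_Y)$ is {\it wild} if every $c_j$ is zero in $k$.

\begin{lemm}\label{lemm:tangent}
Let $W\subset\Mor(B,Y)$ be a locally closed subvariety whose generic member $P$ is not contained in $D_Y$. Let $\Lambda$ be the finite extension of $k(W)$ generated by the geometric points of $P^{-1}(D_Y)$, and let $w$ be the number of wild points on $B_\Lambda$. Then $\partial P\in H^0(\cN_P)$ for all $\partial\in\fd$, and
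\[
\dim W\leq\rho(P)+w,\qquad \deg\cN_P=-(K_Y+D_Y)\cdot P+\#P^{-1}(D_Y)-w.
\]
\end{lemm}

\begin{proof}
Every $b\in P^{-1}(D_Y)$ is $\Lambda$-rational. So we can take $\varpi=t-t(b)$, where $t\in k(B)$ is \'etale at $b$. The two statements about $\cN_P$ then follow from \eqref{eq:local}, applied to $\partial$ and to $d/dt$.

Suppose that $\partial P=0$. Then $\partial$ kills $k(W)$, since $H^0(P^*T_Y)$ is the tangent space of $\Mor(B,Y)$. If $b$ is not wild, \eqref{eq:local} shows that $\partial\varpi=-\partial(t(b))$ vanishes, so $\partial$ kills the coordinates of $b$. Thus $\partial$ is determined by the $w$ values $\partial(t(b))$ at the wild points. Hence $\dim\fd_P\leq w$.
\end{proof}

\subsection{Ultraproducts}\label{ss:ultra}

Fix a non-principal ultrafilter on $\mathbb N$. ``Almost all $\nu$'' means all $\nu$ in some member of it. Given a sequence $(k_\nu,B_\nu,\Lambda_\nu)$ as in Section~\ref{ss:derivations}, we write $k$, $\Lambda$, $\Omega$ and $\fd$ for the ultraproducts of the $k_\nu$, $\Lambda_\nu$, $\Omega_\nu$ and $\fd_\nu$. The field $k$ is algebraically closed, and $\fd$ acts on $\Omega$ by $k$-derivations. Annihilators and ranks are defined as before, and they commute with ultraproducts.

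A homomorphism from a finitely generated ring to $k$ is induced by homomorphisms to $k_\nu$ for almost all $\nu$, and likewise for $\Lambda$ and $\Omega$. Hence any finite collection of varieties, morphisms and divisors over a subfield of $k$ can be spread out and then specialized to $k_\nu$ for almost all $\nu$. We use the same letters for the specializations. An $\Omega$-point $P$ of such a variety is represented by $\Omega_\nu$-points $P_\nu$. If $P$ lies over the generic point, then for any given proper closed subset, almost all $P_\nu$ lie outside it.

\subsection{Toroidal models and weak positivity}

In this subsection the ground field is algebraically closed of characteristic $0$. We use two known theorems.

\begin{theo}[{\cite[Theorem 2.1, Propositions 4.4 and 5.1]{AK00}}]\label{theo:AK}
Let $\varphi:Y\to T$ be a surjective morphism of projective varieties with geometrically integral generic fiber, and fix a proper closed subset of $Y$.
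\begin{enumerate}
\item After projective birational modifications, $Y$ and $T$ are smooth and $\varphi$ is toroidal for SNC divisors $D_Y$ and $D_T$, where $D_Y$ contains the preimage of the given subset.
\item For such a model there is a morphism $T'\to T$, a toroidal modification followed by a Kawamata cover, with the following property. The variety $T'$ is smooth and projective, and the normalized main component $Y'$ of $Y\times_TT'$ is toroidal and equidimensional over $T'$ with reduced fibers.
\end{enumerate}
\end{theo}

In (1), the vertical components of $D_Y$ are those of $\varphi^{-1}(D_T)$, and there is an exact sequence of vector bundles
\begin{equation}\label{eq:logtangent}
0\to T^{\log}_{Y/T}\to T_Y(-\log D_Y)\to\varphi^*T_T(-\log D_T)\to0.
\end{equation}
Thus $\det T^{\log}_{Y/T}=\cO(-M)$, where
\[
M=K_Y+D_Y-\varphi^*(K_T+D_T).
\]
Toroidal modifications, and finite covers \'etale outside the boundary, preserve log canonical classes. So in (2) the class $M$ pulls back to the analogous class on $Y'$.

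\begin{theo}[{\cite[Theorem 4.13]{Cam04}, \cite[Theorem 1.1]{Fuj17}}]\label{theo:weakpos}
Let $\psi:Z\to T$ be a surjective morphism of smooth projective varieties. Let $\Gamma$ be an effective $\QQ$-divisor such that $(Z,\Gamma)$ is klt over the generic point of $T$. For $m$ sufficiently divisible, $\mathcal F=\psi_*\cO(m(K_{Z/T}+\Gamma))$ is weakly positive. In particular, if $G$ is an ample divisor on $T$, then $(\Sym^\beta\mathcal F)^{\vee\vee}(\beta G)$ is generically generated by global sections for some $\beta\geq1$.
\end{theo}

This form follows from the case of an SNC boundary. Pass to a log resolution and keep the positive horizontal part of the crepant boundary. This replaces $\mathcal F$ by a subsheaf of the same rank.

\section{Construction of auxiliary subvarieties}

We first show that if a tuple has many deformations compared to its height, then it satisfies many algebraic relations over a field of constants. The lemma holds in every characteristic.

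\begin{lemm}\label{lemm:wronskian}
In the setting of Section~\ref{ss:derivations}, let $z\in\Omega^s$, and let $N\geq1$ be an integer with $\rho(z)>s^2N$. Then there is a subspace $\fd_z\subset\fg\subset\fd$ of rank $r\geq1$ on $z$ with the following property. For every $m\geq1$, the monomials in $z$ of degree at most $m$ span a space of dimension at most
\[
2\left(1+\frac{2m\,h(z)}{N}\right)^{r}
\]
over the field of constants $\Omega^{\fg}$.
\end{lemm}

\begin{proof}
We construct subspaces $\fd=\fg_0\supset\dots\supset\fg_s\supset\fd_z$. Suppose that $\fg_j$ has rank $r_j$ on $z$. Choose $\xi_1,\dots,\xi_{r_j}\in\fg_j$ such that the vectors $\xi_az$ are independent over $\Omega$. Choose a set $I_j\subset B(k)$ of $N$ points at which $z$ is regular and these vectors remain independent. Put
\[
\fg_{j+1}=\{\partial\in\fg_j\mid(\partial z)(b)=0\text{ for all }b\in I_j\}.
\]
For $b\in B(k)$ we have $(\partial z)(b)=\partial(z(b))$. So each $\fg_j$ is the annihilator of a subset of $\Lambda$, and is therefore closed under the Lie bracket. The codimension of $\fg_s$ is at most $s^2N<\rho(z)$. Hence $s\geq r_0\geq\dots\geq r_s\geq1$, and $r_j=r_{j+1}$ for some $j$. Put $\fg=\fg_j$, $r=r_j$ and $I=I_j$, and keep the corresponding $\xi_a$. Choose $\partial_1,\dots,\partial_r\in\fg_{j+1}$ of rank $r$ on $z$.

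Let $v=(v_1,\dots,v_e)$ be monomials in $z$ of degree at most $m$ that are independent over $\Omega^\fg$. Let $U_l\subset\Omega^e$ be the $\Omega$-span of the vectors $\mathcal Dv$, where $\mathcal D$ is a product of at most $l$ elements of $\fg$. The orthogonal complement of $\bigcup_lU_l$ is stable under $\fg$, so its reduced echelon basis has entries in $\Omega^\fg$. It is orthogonal to $v$, so it is zero. Thus the $U_l$ exhaust $\Omega^e$.

Elements of $\Omega\otimes_\Lambda\fg$ act on $\operatorname{gr}U=\bigoplus_lU_l/U_{l-1}$ by $\Omega$-linear operators of degree one. These operators commute because $\fg$ is closed under the bracket. The module $\operatorname{gr}U$ is generated by $v$, and an element that kills $z$ kills $v$. So $\operatorname{gr}U$ is a quotient of $\Sym(E)$, where $E\subset\Omega^s$ is the $r$-dimensional span of $\fg z$.

Choose monomials $\mathcal D_1,\dots,\mathcal D_e$ in $\partial_1,\dots,\partial_r$, of orders $l_1,\dots,l_e$, such that the $\mathcal D_av$ give a homogeneous basis of $\operatorname{gr}U$. The Wronskian
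\[
\mathrm{Wr}=\det(\mathcal D_1v,\dots,\mathcal D_ev)\in\Omega^\times
\]
depends only on the classes of the $\mathcal D_av$ in $U_{l_a}/U_{l_a-1}$. We compare its zeros and poles.

Let $b\in I$. Each $\partial_az$ is a combination of the $\xi_cz$ with coefficients in the maximal ideal $\mathfrak m_b$. Hence $\mathcal D_av$ is congruent modulo $U_{l_a-1}$ to a combination of vectors $\xi_{c_1}\cdots\xi_{c_{l_a}}v$ with coefficients in $\mathfrak m_b^{l_a}$. These vectors are regular at $b$. Therefore $\ord_b\mathrm{Wr}\geq\sum_al_a$.

Now let $b$ be any closed point. Let $\mu\geq0$ be the largest pole order of an entry of $z$ at $b$, and put $u=\varpi^{m\mu}$. Then $\mathcal D_a(uv)$ is regular at $b$, and it is congruent to $u\mathcal D_av$ modulo $U_{l_a-1}$. So $u^e\,\mathrm{Wr}$ is regular at $b$.

It follows that $N\sum_al_a\leq e\,m\,h(z)$. So at least half of the $\mathcal D_a$ have order at most $2m\,h(z)/N$. There are at most $(1+2m\,h(z)/N)^r$ monomials of such an order.
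\end{proof}

\begin{theo}\label{theo:auxiliary}
In the setting of Section~\ref{ss:ultra}, suppose that $k$ has characteristic $0$. Let $\overline F\subset k$ be an algebraically closed subfield, $X$ a projective $\overline F$-variety, and $P\in X(\Omega)$. Then there is a tuple $z\in\Omega^s$ with $s\geq1$, generating a field $R=\overline F(z)$, such that
\begin{enumerate}
\item the closure $Y_R$ of $P$ in $X_R$ is geometrically integral, and $R$ is its field of definition over $\overline F$;
\item the rank of $\fd_z$ on $P$ equals $\dim Y_R$; and
\item for every $\eta>0$, we have $\rho(z_\nu)\leq\eta\,h(z_\nu)+s^2$ for almost all $\nu$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $R\subset\Omega$ be finitely generated over $\overline F$, with annihilator $\fd_R$. Call $R$ {\it admissible} if $\fd_R$ spans $\Der_R(R(P),\Omega)$, or equivalently if its rank on $P$ is $\trdeg_RR(P)$. The field $\overline F(P)$ is admissible. Choose an admissible $R$ for which $r=\trdeg_RR(P)$ is maximal.

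Replacing $R$ by its algebraic closure in $R(P)$ does not change $\fd_R$, and makes $Y_R$ geometrically integral. Replacing $R$ next by the field of definition of $Y_R$ does not change $r$, and can only enlarge $\fd_R$. Let $z$ generate the resulting field. Then (1) and (2) hold.

Suppose that (3) fails for some $\eta$. Let $N_\nu$ be the largest integer with $s^2N_\nu<\rho(z_\nu)$. For almost all $\nu$ we have $N_\nu\geq1$ and $h(z_\nu)/N_\nu\leq s^2/\eta$. Let $\fg_\nu$ be given by Lemma~\ref{lemm:wronskian}, and let $\fg$ be the ultraproduct. It contains $\fd_R$ and has rank $r'\geq1$ on $z$. The monomials in $z$ of degree at most $m$ span a space of dimension $O(m^{r'})$ over $\Omega^\fg$. So there is a subfield $R'\subset\Omega^\fg$, finitely generated over $\overline F$, with $\trdeg_{R'}R'(z)\leq r'$.

The subspace $\fd_R\subset\fg$ kills $z$ and has rank $r$ on $P$. Hence the rank of $\fg$ on $(z,P)$ is at least $r'+r$, while $\trdeg_{R'}R'(z,P)\leq r'+r$. So $\fg$ spans $\Der_{R'}(R'(z,P),\Omega)$. In characteristic $0$ derivations extend along field extensions, so $R'$ is admissible. By the maximality of $r$, the closure $Y'$ of $P$ in $X_{R'}$ has dimension at most $r$.

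On the other hand, $\fd_R$ kills the compositum $RR'$, so $P$ still has transcendence degree $r$ over it. Thus $P$ is the generic point of the base change of $Y_R$ to $RR'$. It follows that $Y_R$ is geometrically an irreducible component of $Y'$. Its field of definition $R$ is therefore algebraic over $R'$. But then $\fg$ kills $z$, which contradicts $r'\geq1$.
\end{proof}

\section{Positivity on families of subvarieties}\label{sec:positivity}

In this section the ground field is algebraically closed of characteristic $0$. Let $(X,D=\sum_iD_i)$ be a smooth projective SNC pair of dimension $n$. Let $\Delta=\sum_i(1-\theta_i)D_i$ with $\theta_i\in(0,1]\cap\QQ$. Let $\pi:X\to S$ be a morphism to a projective scheme. Let $L$ be a big and nef $\QQ$-divisor such that $K_X+\Delta+L+\pi^*G_S$ is $\QQ$-effective for some line bundle $G_S$ on $S$.

Let $\varphi:(Y,D_Y)\to(T,D_T)$ be as in Theorem~\ref{theo:AK}(1), of relative dimension $r$. Let $f:Y\to X$ be a dominant morphism with $f^{-1}(D)\subset D_Y$. We assume that $f$ maps a general fiber $Y_t$ birationally onto a subvariety of a fiber of $\pi$, and that $t\mapsto f(Y_t)$ is generically injective.

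For a horizontal component $E$ of $D_Y$, put
\[
\theta_E=\begin{cases}\min\{1,\sum_i\theta_i\ord_Ef^*D_i\}&\text{if }E\subset f^{-1}(D),\\ 1&\text{otherwise.}\end{cases}
\]
Put $\Theta=\sum_E\theta_EE$ and $\Delta_Y=\sum_E(1-\theta_E)E$.

\begin{prop}\label{prop:positivity}
Let $G$ be an ample divisor on $T$. Then $M-\Theta+f^*L-\epsilon\varphi^*G$ is $\QQ$-effective for some rational $\epsilon>0$.
\end{prop}

\begin{proof}
We first consider the geometric generic fiber $\Phi$ of $\varphi$. Let $D'=f^{-1}(D)_{\mathrm{red}}$. The bundle $\Omega^1_Y(\log D')|_\Phi$ is an extension of $\Omega^1_\Phi(\log D')$ by a trivial bundle. So its $n$-th exterior power has a natural quotient that is a direct sum of copies of $\cO(K_\Phi+D')$. At a general point, $df$ is surjective and is injective on $T_\Phi$. Hence $f^*\cO(K_X+D)$ has nonzero image in this quotient, and $K_\Phi+D'-f^*(K_X+D)$ is effective. Along $\Phi$ we have $\Delta_Y\geq D'-\sum_i\theta_if^*D_i$, and $f^*\pi^*G_S$ is trivial. Therefore
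\begin{equation}\label{eq:fiber}
K_\Phi+\Delta_Y+f^*L\quad\text{is $\QQ$-effective on $\Phi$.}
\end{equation}

Next take $\varphi':Y'\to T'$ as in Theorem~\ref{theo:AK}(2). Let $M'$ and $L'$ be the pullbacks of $M$ and $f^*L$. Let $\Theta'$ and $\Delta'$ be the horizontal parts of the pullbacks of $\Theta$ and $\Delta_Y$. Since the fibers are reduced, $M'-\Theta'=K_{Y'/T'}+\Delta'$. Let $G'$ be an ample divisor on $T'$. It is enough to show that
\begin{equation}\label{eq:goal}
K_{Y'/T'}+\Delta'+L'-\epsilon'\varphi'^*G'
\end{equation}
is $\QQ$-effective for some $\epsilon'>0$. Indeed, we can then replace $G'$ by a small multiple of the pullback of $G$, and push forward to $Y$.

Let $Y^\circ\subset Y'$ be the smooth locus of $\varphi'$. It contains the generic fiber, and its complement has codimension at least $2$. Let $\psi:Z\to T'$ be a smooth projective compactification of the $\ell$-th fiber power of $Y^\circ$ over $T'$, on which the projections to $Y'$ are morphisms. Let $L_Z$ be the sum of the $\ell$ pullbacks of $L'$. Let $\Delta_Z$ be the closure of the sum of the pullbacks of $\Delta'|_{Y^\circ}$.

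For $\ell$ large, $\ell$ general points of a general $f(Y_t)$ lie on only finitely many members of the family. So $Z\to X^\ell$ is generically finite onto its image. Since each of its components $Z\to X$ is dominant, $L_Z$ is big and nef. By Kodaira's lemma we can write
\[
L_Z\sim_\QQ\delta\psi^*G'+\Gamma,
\]
where $\delta>0$, $\Gamma\geq0$, and $(Z,\Delta_Z+\Gamma)$ is klt over the generic point of $T'$.

Take $m$ sufficiently divisible with $m\delta\geq2$, and apply Theorem~\ref{theo:weakpos} to $\mathcal F=\psi_*\cO(m(K_{Z/T'}+\Delta_Z+\Gamma))$. Let $T^\circ\subset T'$ be the locus where $\mathcal F$ is locally free. Its complement has codimension at least $2$. By \eqref{eq:fiber}, the generic stalk of $\mathcal F$ contains the $\ell$-fold external product of a nonzero section with itself. No power of this product vanishes identically on the diagonal $Y^\circ\subset Z$. So the generic generation of $(\Sym^\beta\mathcal F)(\beta G')$ over $T^\circ$ gives a section of
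\[
\beta m(K_{Z/T'}+\Delta_Z+L_Z)-\beta(m\delta-1)\psi^*G'
\]
on $\psi^{-1}(T^\circ)$ whose restriction to the diagonal is nonzero. Thus \eqref{eq:goal}, with $\epsilon'=(m\delta-1)/(m\ell)$, is $\QQ$-effective on $Y^\circ\cap\varphi'^{-1}(T^\circ)$. As $\varphi'$ is equidimensional, the complement of this set has codimension at least $2$ in the normal variety $Y'$. So \eqref{eq:goal} is $\QQ$-effective on $Y'$.
\end{proof}

\section{Dimensions of families of Campana curves}\label{sec:dimension}

Let $A$ be a finitely generated domain whose fraction field $F$ has characteristic $0$. We fix
\begin{itemize}
\item an integral smooth projective $A$-scheme $X$ of relative dimension $n$, with a morphism $\pi:X\to S$ to a projective $A$-scheme;
\item a relative SNC divisor $D=\sum_iD_i$, and $\Delta=\sum_i(1-\theta_i)D_i$ with $\theta_i\in(0,1]\cap\QQ$; and
\item a $\QQ$-line bundle $L$ that is big and nef on $X_F$, such that $K_X+\Delta+L+\pi^*G_S$ is $\QQ$-effective on $X_F$ for some line bundle $G_S$ on $S$.
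\end{itemize}
Let $P$ be a map to $X$ from a curve over an algebraically closed field, with image not contained in $D$. For $b\in P^{-1}(D)$ put
\[
\df_b(P)=\max\Big\{0,\ 1-\sum_i\theta_i\ord_bP^*D_i\Big\},
\]
and put $\df_b(P)=0$ at all other points. The {\it defect} of $P$ is $\df(P)=\sum_b\df_b(P)$. For $\theta_i=1/m_i$, the weak Campana condition at $b$ says that $\df_b(P)=0$.

\begin{theo}\label{theo:dimension}
There are a dense open $U\subset X\setminus D$ and a constant $c$ with the following property. Let $k$ be an algebraically closed field over $A$, and let $B$ be a curve over $k$. Let $W\subset\Mor(B,X_k)$ be a locally closed subvariety whose members all have the same composition with $\pi$. Suppose that its geometric generic member $P$ meets $U$. Then
\begin{enumerate}
\item $\dim W\leq L\cdot P+\df(P)+c$; and
\item if $S=\Spec A$ and $B=\PP^1$, then $\dim W\leq L\cdot P+\df(P)+n$.
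\end{enumerate}
\end{theo}

Note that $U$ may omit the fibers over finitely many primes. This is how small characteristics are excluded.

\begin{proof}
The scheme $X$ has countably many open subsets. Choose dense open sets $X\setminus D\supset U_1\supset U_2\supset\cdots$ such that every dense open set contains one of them. Suppose that (1) or (2) fails. For each $\nu$ we then have a counterexample $(k_\nu,B_\nu,W_\nu,P_\nu)$ to that statement, with $U=U_\nu$ and $c=\nu$. Define $\Lambda_\nu$ as in Lemma~\ref{lemm:tangent} for the pair $(X,D)$, and form the ultraproducts.

\smallskip
{\it Step 1: the auxiliary family.} The point $P\in X(\Omega)$ lies over the generic point of $X$. So $k$ contains an algebraic closure $\overline F$ of $F$, and $P$ is a generic point of a component of $X_{\overline F}$. We apply Theorem~\ref{theo:auxiliary} to this component, and obtain $z\in\Omega^s$, $R$ and $Y_R$. Put $r=\dim Y_R$.

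By Theorem~\ref{theo:AK}(1), the extension $R(P)/R$ has a toroidal model $\varphi:(Y,D_Y)\to(T,D_T)$ over $\overline F$. We may assume that $(1:z):T\to\PP^s$ and the natural map $f:Y\to X_{\overline F}$ are morphisms, and that $f^{-1}(D)\subset D_Y$. All of $\fd$ kills $\pi(P)$. By Theorem~\ref{theo:auxiliary}(2), $Y_R$ therefore lies in a fiber of $\pi$. Together with Theorem~\ref{theo:auxiliary}(1), this gives the assumptions of Section~\ref{sec:positivity}.

Let $\Theta$, $G$ and $\epsilon$ be as in Proposition~\ref{prop:positivity}. Every component of $f^{-1}(D)$ appears in $\Theta$ or in $\varphi^*D_T$, so we can choose $\kappa\geq1$ with
\begin{equation}\label{eq:kappa}
f^*D\leq\kappa(\Theta+\varphi^*D_T).
\end{equation}

We now specialize all of these data. What follows holds for almost all $\nu$, and we drop the index. The characteristic $p$ is either $0$ or larger than any prescribed bound. When it is $0$, we read $1/p$ as $0$. The inclusion $R(P)\subset\Omega$ gives a lift $\widetilde P:B_\Lambda\to Y$ of $P$. Put $Q=\varphi\circ\widetilde P$. Since $z$ generates $R$, the space $\fd_z$ kills $Q$. The image of $\widetilde P$ is not contained in any prescribed proper closed subset of $Y$. So Proposition~\ref{prop:positivity} gives
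\begin{equation}\label{eq:gain}
(\Theta-M)\cdot\widetilde P\leq L\cdot P-\epsilon\,G\cdot Q.
\end{equation}

\smallskip
{\it Step 2: deformations along the fibers.} Let $\cT=\widetilde P^*T^{\log}_{Y/T}$. It has rank $r$ and degree $-M\cdot\widetilde P$. For $\partial\in\fd_z$, the vector $\partial\widetilde P$ is a rational section of $\cT$. Let $\cT'\supset\cT$ be the sheaf generated by $\cT$ and these sections. By Theorem~\ref{theo:auxiliary}(2), $\cT'$ contains $\cO^r$ with torsion quotient, so $h^0(\cT')\leq\deg\cT'+r$. The sections $\partial\widetilde P$ form a $\Lambda$-vector space of dimension at least $\rho(P)-\rho(z)$.

For a closed point $b$ of $B_\Lambda$, let $n_b$ be the length of $\cT'/\cT$ at $b$, increased by $1$ if $b$ is a wild point of $P$ with respect to $D$. Lemma~\ref{lemm:tangent} gives
\begin{equation}\label{eq:count}
\dim W\leq\rho(z)+r-M\cdot\widetilde P+\sum_bn_b\deg b.
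\end{equation}
We claim that
\begin{equation}\label{eq:nb}
n_b\leq\ord_b\widetilde P^*\Theta+\df_b(P)+\frac{2\kappa}p\ord_bQ^*D_T.
\end{equation}

By \eqref{eq:logtangent}, $\cT$ is a subbundle of $\widetilde P^*T_Y(-\log D_Y)$. So \eqref{eq:local} shows that $\cT'/\cT$ has length at most $1$ at $b$. The length is $0$ unless $\widetilde P(b)\in D_Y$ and $\partial\varpi$ is a unit for some $\partial\in\fd_z$.

If $b$ is wild, then $\ord_bP^*D\geq p$. By \eqref{eq:kappa} and $p\geq2\kappa$, the right side of \eqref{eq:nb} is then at least $2$. So assume that $b$ is not wild and that $n_b=1$. Choose $\partial\in\fd_z$ with $\partial\varpi$ a unit. There are three cases.
\begin{itemize}
\item Suppose that $Q(b)\in D_T$. The pullback $x$ of a local equation of $D_T$ satisfies $\partial x=0$. Since $\partial x/x-\ord_b(x)\,\partial\varpi/\varpi$ is regular, $p$ is positive and divides $\ord_b(x)$. So the last term of \eqref{eq:nb} is at least $1$.
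\item Suppose that $\widetilde P(b)$ lies on a horizontal component $E$ with $\theta_E=1$. Then the first term is at least $1$.
\item Otherwise, every component $E$ of $D_Y$ through $\widetilde P(b)$ is horizontal with $\theta_E<1$. Then $b\in P^{-1}(D)$, so $b$ is $\Lambda$-rational, and $\Theta=\sum_i\theta_if^*D_i$ near $\widetilde P(b)$. The first two terms add up to at least $1$ by the definition of $\df_b$.
\end{itemize}
This proves \eqref{eq:nb}. Combining \eqref{eq:gain}, \eqref{eq:count} and \eqref{eq:nb}, we get
\[
\dim W\leq L\cdot P+\df(P)+r+\rho(z)+\frac{2\kappa}pD_T\cdot Q-\epsilon\,G\cdot Q.
\]
Since $G$ is ample, $h(z)$ and $D_T\cdot Q$ are at most a fixed multiple of $G\cdot Q$. Apply Theorem~\ref{theo:auxiliary}(3) with $\eta$ small. For almost all $\nu$ we obtain
\begin{equation}\label{eq:final}
\dim W\leq L\cdot P+\df(P)+r+s^2-\frac\epsilon2\,G\cdot Q.
\end{equation}
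The numbers $r$ and $s$ do not depend on $\nu$. So our sequence cannot consist of counterexamples to (1), and (1) is proved.

\smallskip
{\it Step 3: rational curves.} Suppose that the sequence consists of counterexamples to (2). By \eqref{eq:final}, the degrees $G\cdot Q_\nu$ are bounded for almost all $\nu$. So the $Q_\nu$ define a point of $\Mor(\PP^1,T)$ with values in the ultraproduct of the $\Lambda_\nu$. Let $W'$ be its closure over $\overline F$. The evaluation map $W'\times\PP^1\to T$ is dominant, because the ultraproduct of the $Q_\nu$ lies over the generic point of $T$. By generic smoothness in characteristic $0$ and Lemma~\ref{lemm:tangent}, the sheaf $\cN$ of the generic member of $W'$, formed with respect to $D_T$, is generically generated by global sections. On $\PP^1$ this implies global generation. By spreading out, $\cN_Q$ is globally generated for almost all $\nu$.

Put $\mathcal E=\cN_{\widetilde P}+\cT'\subset\widetilde P^*T_Y$. By \eqref{eq:logtangent}, $d\varphi$ maps $\mathcal E$ onto $\cN_Q$. The kernel has rank $r$ and contains $\cT'$, so it is globally generated. As we are on $\PP^1$, the extension $\mathcal E$ is globally generated too. By Lemma~\ref{lemm:tangent}, $df$ maps $\mathcal E$ into $\cN_P$, and this map is generically surjective. So $\cN_P$ is globally generated, and $h^0(\cN_P)=\deg\cN_P+n$. Using Lemma~\ref{lemm:tangent} again, we find
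\begin{align*}
\dim W&\leq n-(K_X+D)\cdot P+\#P^{-1}(D)\\
&\leq n-(K_X+\Delta)\cdot P+\df(P)\ \leq\ n+L\cdot P+\df(P).
\end{align*}
The last inequality holds for almost all $\nu$ because $K_X+\Delta+L$ is $\QQ$-effective. This contradiction proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:geometric}]
Take a log resolution $\mu:X'\to X$ that is an isomorphism over the SNC locus. Write $K_{X'}+\Delta'=\mu^*(K_X+\Delta)+E$, where $\Delta'$ and $E$ are effective with no common component. The coefficients of $\Delta'$ are less than $1$. The divisor $L=-\mu^*(K_X+\Delta)$ is big and nef, and $K_{X'}+\Delta'+L\sim_\QQ E$. Campana curves lift to curves on $X'$ that avoid the exceptional locus and have defect $0$. Spread these data out over a finitely generated subring $A$ of the ground field, and apply Theorem~\ref{theo:dimension} with $S=\Spec A$.
\end{proof}

\section{Counting Campana points}

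We pass from dimensions to point counts by a standard use of B\'ezout's inequality. The resulting bound is uniform in the curve and in the finite field. We keep the data fixed at the start of Section~\ref{sec:dimension}.

\begin{theo}\label{theo:uniform}
There are a dense open $U\subset X\setminus D$ and a constant $C$ with the following property. Let $\FF_q$ be a finite field over $A$, and let $B$ be a curve of genus $g$ over $\FF_q$. Let $\sigma:B\to S$ be a morphism over $A$, let $\Sigma$ be a finite set of closed points of $B$, and let $d\geq0$. Consider the maps $P:B\to X$ over $\sigma$ that meet $U$, satisfy $L\cdot P\leq d$, and have $\df_b(P)=0$ for all $b\notin\Sigma$. Their number is at most
\[
(Cq)^{d+\deg\Sigma+C(g+1)}.
\]
\end{theo}

\begin{proof}
All implied constants depend only on the fixed data. Embed $X$ in $\PP^N_A$, with hyperplane class $H$. Since $L$ is big, we can shrink the open set $U$ of Theorem~\ref{theo:dimension} so that $H\cdot P=O(d)$ for the maps being counted. Choose $e$ such that every fiber of $\pi$ is cut out in $\PP^N$ by forms of degree $e$, and each $D_i$ is cut out in $X$, as a scheme, by forms $G_{ij}$ of degree $e$.

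Let $\mathcal G$ be the finite set of vectors $\mathbf c=(c_i)$ of nonnegative integers with $1\leq\sum_i\theta_ic_i<3$. Every such vector with $\sum_i\theta_ic_i\geq1$ is a sum of elements of $\mathcal G$. So for each $P$ being counted we can write
\[
P^*D_i=\Gamma_i+\sum_{\mathbf c\in\mathcal G}c_iE_{\mathbf c},
\]
where the $\Gamma_i$ and $E_{\mathbf c}$ are effective of degree $O(d)$, and $\Gamma_i$ is supported on $\Sigma$. Fix the divisors $\Gamma_i$, with defining sections $\gamma_i$. Fix also the isomorphism classes of $P^*H$ and of the $\cO(E_{\mathbf c})$. Since $\#\mathrm{Pic}^0(B)\leq(4q)^g$, there are at most $2^{O(d+\deg\Sigma+1)}(4q)^{O(g)}$ choices.

The map $P$ is given by sections $x_0,\dots,x_N$ of $P^*H$, and $E_{\mathbf c}$ by a section $y_{\mathbf c}$. The $x_j$ satisfy the equations of the fiber of $\pi$ over the generic point of $B$. Moreover,
\[
G_{ij}(x)=u_{ij}\,\gamma_i\prod_{\mathbf c}y_{\mathbf c}^{c_i}
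\]
for sections $u_{ij}$ of fixed line bundles of degree $O(d)$. These are equations of bounded degree in the $O(d+1)$ coordinates of $(x,y,u)$ over $\FF_q$. Let $Z$ be the affine algebraic set they define. By B\'ezout's inequality, the degrees of its geometric irreducible components add up to $2^{O(d+1)}$.

Let $Z^\circ\subset Z$ be the open subset defined by the following conditions. The $x_j$ have no common zero; for each $i$ the $u_{ij}$ have no common zero; the $y_{\mathbf c}$ are nonzero; and the map defined by $x$ meets $U$ and has $L$-degree at most $d$. Each $P$ being counted comes from a point of $Z^\circ(\FF_q)$. A geometric point of $Z^\circ$ gives a map over $\sigma$ of defect at most $\deg\Sigma$. This map determines $x$ and the $y_{\mathbf c}$ up to scalars and finitely many choices, and these determine $u$. So Theorem~\ref{theo:dimension} gives
\[
\dim Z^\circ\leq d+\deg\Sigma+c+1+\#\mathcal G.
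\]
An affine variety over $\overline{\FF}_q$ of dimension $w$ and degree $\delta$ contains at most $\delta q^w$ points with coordinates in $\FF_q$. Summing over the components and over the choices made above proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:fano}]
There are finitely many possible multiplicities, so we fix them. The coefficients of the defining forms range over an affine space over $\ZZ$, and those defining a Fano orbifold form a constructible subset. By Noetherian induction, it suffices to fix an integral locally closed subscheme $S^\circ$ inside this subset, and to treat the orbifolds parametrized by a dense open part of it. If the generic point of $S^\circ$ has positive characteristic, we increase $p_0$.

Otherwise, choose a projective compactification $S$ of $S^\circ$. Embed the generic member by a multiple of its anticanonical class, and take its closure over $S$. Resolve this closure and its boundary over $\QQ$, without changing the generic fiber. After adding vertical divisors, the anticanonical class of the generic member extends to an ample $\QQ$-divisor $L$. Inverting finitely many primes, we obtain data $(X,\Delta,L,\pi)$ as in Section~\ref{sec:dimension}. Let $U$ be given by Theorem~\ref{theo:uniform}. Shrink $S^\circ$ so that over it $X$ is the given family, $L$ is anticanonical on the fibers, and $U$ meets every fiber.

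Let $K=\FF_q(B)$. A point of $S^\circ(K)$ extends to a map $\sigma:B\to S$. The $K$-points of the corresponding orbifold are the maps $P:B\to X$ over $\sigma$, and $q^{L\cdot P}$ is an anticanonical height. Any two such heights differ by a bounded factor, and any two models agree away from finitely many places. After enlarging $\Sigma$, Theorem~\ref{theo:uniform} bounds the number of weak Campana points in $U$ of height at most $T$ by $O(T^{1+\log C/\log q})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $H$ be the hyperplane class. Replacing each $m_i$ by $\min\{m_i,m\}$ enlarges the set of weak Campana points. Since $eH-D_i$ is effective, it increases $a(X,\Delta,H)$ by at most $e^2/m$. So, after decreasing $\epsilon$, we may assume that the multiplicities are finite and fixed.

We run the same Noetherian induction over the parameter space of all smooth orbifolds of complexity at most $e$. Let $a_0$ be the invariant $a(X,\Delta,H)$ of the generic member over $S^\circ$, in characteristic $0$. By \cite[Theorem 0.2]{BDPP13}, a divisor that is not pseudo-effective has negative degree on a covering family of curves. Such a family spreads out. So after shrinking $S^\circ$, every member has invariant $a\geq a_0-\epsilon/3$.

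Choose a rational number $t$ with $a_0<t<a_0+\epsilon/3$. Then $K_X+\Delta+tH$ is big on the generic member. Extend $tH$ to an ample $\QQ$-divisor $L$ on a model, as in the previous proof. Theorem~\ref{theo:uniform} gives the bound $O(T^{t(1+\log C/\log q)})$. Since $q\geq p$ and $t<a+2\epsilon/3$, this exponent is less than $a+\epsilon$ once $p$ is large.
\end{proof}

\end{document}
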